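\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[a4paper, margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}
\usepackage{enumitem}
\usepackage{hyperref}
\hypersetup{hidelinks}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{definition*}{Definition}

\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\LPN}{\mathsf{LPN}}
\newcommand{\LSN}{\mathsf{LSN}}
\newcommand{\SLPN}{\mathsf{sympLPN}}
\newcommand{\Ber}{\operatorname{Ber}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{On the stabilizer decoding problem at low noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
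Let LPN and LSN be the problems of decoding a random binary linear code and a random quantum stabilizer code. We prove that the two low-noise assumptions are equivalent: LPN is hard at noise rate $n^{-1+\varepsilon}$ for every $\varepsilon\in(0,1)$ if and only if the same is true of LSN with one logical qubit. The reductions change $\varepsilon$. At the public-key rate $n^{-1/2}$, where the two problems had appeared incomparable, we place LSN between LPN with noise $n^{-24/25}$ and LPN with constant noise.
\end{abstract}

\section{Introduction}

Decoding a random linear code is one of the oldest sources of hardness in cryptography. In the formulation of Blum, Furst, Kearns, and Lipton \cite{BFKL}, called Learning Parity with Noise, one has to recover $x$ from
\[
    (A,\ Ax+f),
    \qquad f\sim\Ber(\eta)^m,
\]
where $A\in\F_2^{m\times k}$ and $x\in\F_2^k$ are uniform. For a noise rate $\eta=\eta(k)$, we say that $\LPN(\eta)$ is \emph{hard} if, for every polynomially bounded $m$, every efficient algorithm succeeds with negligible probability. Alekhnovich \cite{Ale} built public-key encryption from the rate $k^{-1/2}$, and rates as low as $(\log k)^2/k$ have since been used to obtain stronger primitives \cite{BLSV,BLVW}.

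The quantum counterparts of linear codes are the stabilizer codes \cite{CRSS,Got}. Poremba, Quek, and Shor \cite{PQS} introduced their average-case decoding problem under the name Learning Stabilizers with Noise. Khesin, Lu, Poremba, Ramkumar, and Vaikuntanathan \cite{KLPRV} proved that, at high noise, it is at least as hard as LPN. Lu, Poremba, Quek, and Ramkumar \cite{LPQR} then constructed public-key encryption and oblivious transfer from its hardness on $n$ qubits at noise rate $\Theta(n^{-1/2})$. The reduction of \cite{KLPRV} gives no information at that rate, and the relation between the two problems at low noise was left open. In \cite{LPQR} they are described as apparently incomparable, and evidence is given that the quantum problem does not reduce to the classical one.

Throughout, an \emph{efficient algorithm} is a non-uniform family of circuits of polynomial size. The circuits may be taken to be classical everywhere or quantum everywhere. We write $\approx$ for indistinguishability by efficient algorithms.

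Let $V_n=\F_2^{2n}$ have basis $X_1,Z_1,\ldots,X_n,Z_n$ and the symplectic form given by
\[
    \ip{X_i}{Z_l}=\delta_{il},
    \qquad
    \ip{X_i}{X_l}=\ip{Z_i}{Z_l}=0.
\]
The plane spanned by $X_i,Z_i$ is the $i$-th \emph{qubit}. The weight $|v|$ is the number of qubits on which $v$ is nonzero. A subspace $R$ is \emph{isotropic} if $R\subset R^\perp$, and \emph{Lagrangian} if $R=R^\perp$. Under the depolarizing distribution $\mathcal D_p$ on $V_n$, the components on different qubits are independent, and each takes each of its three nonzero values with probability $p/3$.

Let $L$ be a uniform Lagrangian, let $e\sim\mathcal D_p$, and let $u\in V_n$ be uniform, all independent. We say that $\SLPN(p)$ is \emph{hard} if
\begin{equation}
\label{eq:symp}
    (L,\ e+L)\approx(L,\ u+L).
\end{equation}
For $1\le\kappa\le n$, let $B$ be a uniform $2n\times\kappa$ matrix whose columns are pairwise orthogonal and linearly independent modulo $L$, and let $y\in\F_2^\kappa$ be uniform. We say that $\LSN(\kappa,p)$ is \emph{hard} if no efficient algorithm recovers $y$ from
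\[
    (L,\ B,\ By+e+L)
\]
with probability non-negligibly greater than $2^{-\kappa}$. By \cite{KLPRV}, this is equivalent, under quantum reductions, to recovering a random basis state of $\kappa$ logical qubits which has been encoded in a random $n$-qubit stabilizer code and exposed to depolarizing noise of rate $p$.

A constant proportion of Lagrangians are graphs of symmetric matrices $S$. For these, the coset of $e=(x,z)$ is described by $Sx+z$. So the question is, in essence, whether requiring the matrix to be symmetric changes the difficulty of LPN. Our main theorem shows that low-noise LPN implies the hardness of the symplectic problems at every rate $n^{-1+\varepsilon}$.

\begin{theorem}
\label{maintheorem}
For every integer $d\ge5$ there is a constant $C_d$ with the following property. If $\LPN(k^{-1+1/d^2})$ is hard and
\[
    C_d\,n^{-1+\frac2d+\frac1{d^2}}\le p\le\frac34,
\]
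then $\SLPN(p)$ is hard, and $\LSN(\kappa,p)$ is hard for every $1\le\kappa\le n$.
\end{theorem}

For comparison, the reduction in \cite{KLPRV} starts from LPN with dimension $\lfloor np/6\rfloor$, $2n$ samples, and noise rate $p/6$. When $p=O(n^{-1/2})$, any given $\lfloor np/6\rfloor$ of these samples are free of noise with constant probability, so Gaussian elimination solves the starting problem. The case $d=5$ of Theorem~\ref{maintheorem} already reaches
\[
    p\asymp n^{-14/25},
\]
and the exponent tends to $-1$ as $d$ grows. The limit $-1$ cannot be improved, since $e=0$ with constant probability when $p=O(1/n)$.

\paragraph{The converse direction.}
In the public-key range there is also a reduction from the quantum problem to the classical one. It does not require the Lagrangian to be uniform.

\begin{theorem}
\label{converse}
Let $p\ge n^{-1+\varepsilon}$ for some fixed $\varepsilon>0$, and let $p=O(n^{-1/2})$. Suppose that \eqref{eq:symp} holds for some distribution of Lagrangians $L\subset V_n$. Then $\LPN(\eta)$, in dimension $n$, is hard whenever
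\[
    \frac{1-(1-4p/3)^{2pn}}{2}\le\eta(n)\le\frac12.
\]
The left-hand side is at most $\frac43p^2n$, and it is bounded away from $\frac12$.
\end{theorem}

The proof of Theorem~\ref{converse} follows the sample amplification method of D\"ottling \cite{Dot} and of Aggarwal, Gupta, Nguyen, Tan, and Vasudevan \cite{AGNTV}. The latter authors assume that a code and its dual are both hard, and a Lagrangian is its own dual. They need the code to be much longer than the number of samples produced. We avoid that restriction by a short deconvolution argument.

\paragraph{Equivalence of the assumptions.}
Together, the two theorems show that low-noise LSN and low-noise LPN are the same assumption.

\begin{corollary}
\label{cor:equivalence}
Let $1\le\kappa=O(\log n)$. The following statements are equivalent.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\LPN(k^{-1+\varepsilon})$ is hard for every $\varepsilon\in(0,1)$.
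\item $\LSN(\kappa,n^{-1+\varepsilon})$ is hard for every $\varepsilon\in(0,1)$.
\item $\SLPN(n^{-1+\varepsilon})$ is hard for every $\varepsilon\in(0,1)$.
\item For every $\varepsilon\in(0,1)$, some distribution of Lagrangians satisfies \eqref{eq:symp} with $p=n^{-1+\varepsilon}$.
\end{enumerate}
\end{corollary}

The distribution in (iv) may consist of a single Lagrangian for each $n$. The implication from (iv) to (ii) is therefore a reduction from worst-case codes to random codes, with random noise on both sides. For the parameters of the cryptosystems in \cite{LPQR}, we obtain the following.

\begin{corollary}
\label{cor:pke}
Let $p=\Theta(n^{-1/2})$ and $1\le\kappa=O(\log n)$. There is a constant $\eta<1/2$ such that
\[
    \LPN(k^{-24/25})\text{ is hard}
    \quad\Longrightarrow\quad
    \LSN(\kappa,p)\text{ is hard}
    \quad\Longrightarrow\quad
    \LPN(\eta)\text{ is hard}.
\]
\end{corollary}

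Two comments on the scope of these results are in order.

\begin{remark}
Our reductions do not preserve the noise exponent. In particular, we do not prove that LSN at rate $n^{-1/2}$ is equivalent to LPN at rate $k^{-1/2}$, and that finer question remains open. The results concern polynomial hardness and are not meant as estimates of concrete security.
\end{remark}

\begin{remark}
Barriers to random self-reductions of LSN, and to reductions from LSN to LPN, are given in \cite{KLPRV} and \cite{LPQR}, respectively. We do not attempt to randomize a code statistically: the instances that we produce are only computationally indistinguishable from honest ones. One of our tools, Lemma~\ref{lem:search-decision}, is a search-to-decision reduction for $\SLPN$. Such a reduction is noted as unknown in \cite{LPQR}.
\end{remark}

\paragraph{Outline of the argument.}
To prove Theorem~\ref{maintheorem}, we send the coordinate vectors of an LPN instance to sparse, pairwise orthogonal vectors of $V_n$. The image of the LPN code is then isotropic, and we extend it to a random Lagrangian. Most coordinates are sent to single vectors $Z_l$. A set of coordinates slightly larger than the dimension of the code is sent to random vectors $u_1,\ldots,u_N$, whose task is to make the Lagrangian look uniform, even to someone who is shown the error.

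We insert the relevant combinations of the $u_i$ one at a time. If $R$ is the isotropic subspace inserted so far, the next insertion takes place in the Witt quotient $R^\perp/R$. There it becomes a decoding problem for a uniform Lagrangian, which is the problem whose hardness we want to prove. The argument is not circular, because this problem has fewer qubits. We obtain an induction that starts from an information-theoretic statement. Each round multiplies the number of qubits by at least $n^{1/d}$ and, after the first round, multiplies the weight of the error by only about $n^{1/d^2}$.

Section~2 contains the facts about Witt quotients and the general reductions that we need. The induction is carried out in Section~3, which proves Theorem~\ref{maintheorem}. Theorem~\ref{converse} and the two corollaries are proved in Section~4.

\section{Preliminaries}

All objects depend on $n$ and have size polynomial in $n$. Subspaces and cosets are presented in reduced echelon form, so a presentation reveals nothing further. We use non-uniformity in two standard ways. First, a reduction may draw from any distribution that is independent of its challenge, since the best outcome can be built into the circuit. Second, an indistinguishability statement that holds for every sequence of values of some auxiliary data holds uniformly in those data, and hence also for random data.

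For $v\in V_n$, let $|v|_X$ and $|v|_Z$ be the numbers of nonzero $X$-coordinates and $Z$-coordinates of $v$. For a binary vector $z$, put $Z(z)=\sum_lz_lZ_l$. We write $[i]=\{1,\ldots,i\}$, and $\F_2^J$ denotes the space of binary vectors supported on $J$.

We need the theorem of Goldreich and Levin \cite{GL} in the following form.

\begin{proposition}
\label{prop:GL}
Let $v\in V_D$, and suppose that a randomized procedure outputs $\ip vr$ with probability at least $\frac12+\epsilon$ on a uniform input $r\in V_D$. Then an algorithm with access to this procedure outputs $v$ with probability $(\epsilon/D)^{O(1)}$, in time $(D/\epsilon)^{O(1)}$.
\end{proposition}

Witt's theorem \cite[Chapter~7]{Tay} states that every isometry between two subspaces of $V_D$ extends to an isometry of $V_D$. For an isotropic subspace $R$, let $\Lambda(R)$ be the set of Lagrangians containing $R$. The quotient $R^\perp/R$ is a symplectic space of dimension $2(D-\dim R)$, and $L\mapsto L/R$ is a bijection from $\Lambda(R)$ onto its set of Lagrangians. In particular, $|\Lambda(R)|$ depends only on $D-\dim R$, and a uniform element of $\Lambda(R)$ can be sampled by linear algebra.

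\begin{lemma}
\label{lem:witt}
Let $R'\subset R$ and $T$ be isotropic subspaces of $V_D$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $L'$ is uniform in $\Lambda(R')$, then $L=(L'\cap R^\perp)+R$ is uniform in $\Lambda(R)$. For $v\in R^\perp$, the coset $v+L$ can be computed efficiently from $R$, $L'$, and $v+L'$.
\item A uniform Lagrangian meets $T$ nontrivially with probability at most $2^{\dim T-D}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $L^\perp=(L'+R)\cap R^\perp=L$, so $L\in\Lambda(R)$. The isometries fixing $R$ pointwise preserve the law of $L'$ and commute with the map $L'\mapsto L$. By Witt's theorem they act transitively on $\Lambda(R)$, so $L$ is uniform. Any element of the nonempty set $(v+L')\cap R^\perp$ differs from $v$ by an element of $L'\cap R^\perp$, and so represents $v+L$.

For (ii), each nonzero vector lies in a uniform Lagrangian with probability $(2^D-1)/(2^{2D}-1)<2^{-D}$.
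\end{proof}

\begin{definition*}
Let $v\in V_D$ be a random vector, jointly distributed with a string $h$, and let $L$ be an independent uniform Lagrangian. We call $v$ \emph{hidden given $h$} if every efficient algorithm recovers $v$ from $(h,L,v+L)$ with negligible probability. When $h$ is empty, we call $v$ \emph{hidden}.
\end{definition*}

A hidden vector remains hidden if we apply an independent random isometry to it, or condition it on an event of constant probability.

The next lemma is a symplectic version of the sample-preserving search-to-decision reductions in \cite{IN,AIK,MM}. It holds for every distribution of $(v,h)$.

\begin{lemma}
\label{lem:search-decision}
Let $v\in V_D$ be hidden given $h$. Let $L$ be a uniform Lagrangian and $u$ a uniform vector, independent of each other and of $(v,h)$. Given $(v,h)$, let $L_v$ be a uniform Lagrangian containing $v$. Then
\begin{equation}
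\label{eq:pseudo-coset}
    (h,L,v+L)\approx(h,L,u+L)
\end{equation}
and
\begin{equation}
\label{eq:pseudo-plant}
    (h,L_v)\approx(h,L).
\end{equation}
\end{lemma}

\begin{proof}
Guessing $0$, or a random element of the coset, shows that $\Pr[v=0]$ and $2^{-D}$ are negligible. Hence $v$ lies in an independent uniform Lagrangian with negligible probability.

For $r\in V_D$, the transvection $\tau_r(x)=x+\ip xr r$ is an isometry. Given $(h,L,v+L)$ and a uniform $r$, put $L'=\tau_rL$ and compute
\[
    \bigl(h,\ L',\ \tau_r(v+L)\bigr)
    =\bigl(h,\ L',\ v+\ip vr r+L'\bigr).
\]
Here $L'$ is uniform and independent of $(v,h,r)$. Conditionally on $\ip vr=0$, the triple is therefore distributed as the left side of \eqref{eq:pseudo-coset}, up to negligible error. If $v\notin L'$, then every coset of $L'$ has exactly half of its elements in the affine hyperplane $\{r:\ip vr=1\}$. So, conditionally on $\ip vr=1$, the triple is distributed as the right side, again up to negligible error.

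Thus a test with non-negligible advantage $\epsilon$ in \eqref{eq:pseudo-coset} predicts $\ip vr$ with probability at least $\frac12+\frac\epsilon4$, for infinitely many $n$. With probability at least $\epsilon/4$ over $(v,h,L)$, the prediction is correct with conditional probability at least $\frac12+\frac\epsilon8$. Proposition~\ref{prop:GL} then recovers $v$ with non-negligible probability, a contradiction.

For \eqref{eq:pseudo-plant}, given $L$ and a coset of $L$, choose $y$ uniformly in the coset and output
\[
    L''=(L\cap y^\perp)+\F_2y.
\]
If the coset is uniform, then by symmetry $L''$ is uniform and independent of $h$. Suppose that the coset is $v+L$ with $v\notin L$, and write $y=v+l$. Then $L\cap y^\perp=L\cap v^\perp$, and $\ip lv$ is a fair bit. If $\ip lv=0$, then $L''=(L\cap v^\perp)+\F_2v$, which has the law of $L_v$ by Lemma~\ref{lem:witt}(i). If $\ip lv=1$, then $L''=\tau_vL$, which is uniform and independent of $h$. So a test with advantage $\epsilon$ in \eqref{eq:pseudo-plant} gives a test with advantage $\epsilon/2$ in \eqref{eq:pseudo-coset}, up to negligible error.
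\end{proof}

It will be enough to find any hidden vector of small weight.

\begin{lemma}
\label{lem:depolarize}
Let $n^{\varepsilon}\le t\le n/5$ for some fixed $\varepsilon>0$. Suppose that $v\in V_n$ is hidden and always satisfies $|v|\le t$. Then $\SLPN(p)$ is hard for $2t/n\le p\le3/4$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:search-decision}, it suffices to show that $e\sim\mathcal D_p$ is hidden. Suppose not. By the Chernoff bound, $t\le|e|\le n-t$ except with negligible probability. So there is a weight $\omega\in[t,n-t]$ such that a uniform vector of weight $\omega$ is not hidden.

Put $v_i=v+X_1+\cdots+X_i$ for $0\le i\le n$. Then $|v_0|\le t$, $|v_n|\ge n-t$, and consecutive weights differ by at most one. A uniform index $i$ therefore satisfies $|v_i|=\omega$ with probability at least $1/(n+1)$. Let $\phi$ be uniform in the group generated by the permutations of the qubits and the isometries of single qubits. This group is transitive on the vectors of each weight. From $(L,v+L)$ we can compute $(\phi L,\phi v_i+\phi L)$. Conditionally on $|v_i|=\omega$, the vector $\phi v_i$ is uniform of weight $\omega$, and $\phi L$ is an independent uniform Lagrangian. We recover $\phi v_i$, and hence $v$, with non-negligible probability, a contradiction.
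\end{proof}

We also use the familiar fact that a few noiseless samples can be paid for by increasing the dimension.

\begin{lemma}
\label{lem:clean}
Suppose that $\LPN(\eta)$ is hard. Let $k\ge n^{\varepsilon}$ for some fixed $\varepsilon>0$, and let $0\le r\le g$. Let $A$ be a uniform matrix with $k+g$ columns, and let $x\in\F_2^{k+g}$ be uniform. Let the last $r$ coordinates of $f$ be zero, and let the others be independent with law $\Ber(\eta(k))$. Then every efficient algorithm recovers $x$ from $(A,Ax+f)$ with negligible probability.
\end{lemma}

\begin{proof}
Take an LPN instance of dimension $k$. Append $g$ uniform columns to its matrix and $g$ known uniform bits to its secret. Add $r$ noiseless rows which read off $r$ of these known bits. Finally, apply a uniform change of basis to $\F_2^{k+g}$. The result has the stated distribution, conditioned on the last $r$ rows being linearly independent. This event has probability at least $1-2^{-k}$.
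\end{proof}

The last lemma is known from \cite{KLPRV,LPQR}. We include its short proof.

\begin{lemma}
\label{lem:lsn}
If $\SLPN(p)$ is hard, then $\LSN(\kappa,p)$ is hard for every $1\le\kappa\le n$. The converse holds for each $\kappa=O(\log n)$.
\end{lemma}

\begin{proof}
Given $L$, the matrix $B$ can be sampled efficiently, one column at a time. So \eqref{eq:symp} allows us to replace $By+e+L$ by a uniform coset, which is independent of $y$.

Conversely, let a test accept the two sides of \eqref{eq:symp} with probabilities $\alpha_1>\alpha_0$. Apply it to $(L,By+e+L)$. Answer $0$ if it accepts, and a uniform nonzero string otherwise. For $y\ne0$, the coset $By+L$ is uniform among the nonzero cosets of $L$, by symmetry. The success probability is therefore $2^{-\kappa}(1+\alpha_1-\alpha_0)+O(2^{-n})$.
\end{proof}

\section{Proof of Theorem \ref{maintheorem}}

In this section, $d\ge5$ is fixed, $\gamma=1/d^2$, and $\LPN(k^{\gamma-1})$ is assumed to be hard. Implied constants may depend on $d$, and $n$ is large. Put
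\[
    g=\lceil n^{\gamma}\rceil,
    \qquad
    m_0=a_0=b_0=3g,
    \qquad
    \eta_0=\tfrac12.
\]
For $1\le j\le d-1$, define
\begin{gather*}
    k_j=\lceil n^{j/d}\rceil,
    \qquad
    \eta_j=k_j^{\gamma-1},
    \qquad
    N_j=k_j+2g-1,
    \qquad
    M_j=a_{j-1}N_j,\\
    m_j=M_j+N_j,
    \qquad
    a_j=ga_{j-1},
    \qquad
    b_j=g(b_{j-1}+\eta_{j-1}M_j).
\end{gather*}
Since $N_j\sim n^{j/d}$ and $j<d$, we have
\begin{equation}
\label{eq:rates}
    \eta_jN_j=o(g),
    \qquad
    \eta_{j-1}N_j\ll gn^{1/d}.
\end{equation}
It follows by induction that
\begin{equation}
\label{eq:sizes}
    a_j=3g^{j+1},
    \qquad
    b_j\ll g^{j+2}n^{1/d},
    \qquad
    m_{j-1}\le M_j\le m_j\ll g^jn^{j/d}.
\end{equation}

The statement that we prove by induction is the following.

\begin{proposition}
\label{prop:induction}
For each $0\le j\le d-1$, there is a random vector $w^{(j)}\in V_{m_j}$ which always satisfies
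\[
    |w^{(j)}|_X\le a_j,
    \qquad
    |w^{(j)}|_Z\le b_j,
\]
and which has the following property. If $\ell$ is polynomially bounded, $0\le r\le g$, and $z\sim\Ber(\eta_j)^\ell$ is independent of $w^{(j)}$, then
\begin{equation}
\label{eq:padded}
    \bigl(w^{(j)},\,Z(z),\,0\bigr)\in V_{m_j}\oplus V_\ell\oplus V_r
\end{equation}
is hidden.
\end{proposition}

For $j=0$, take $w^{(0)}$ uniform in $V_{3g}$. The vector \eqref{eq:padded} is then uniform on a set of size $2^{6g+\ell}$, while a Lagrangian has $2^{3g+\ell+r}$ cosets. Hence every algorithm, efficient or not, recovers it with probability at most
\begin{equation}
\label{eq:base}
    2^{r-3g}\le2^{-2g}.
\end{equation}

Now fix $j\ge1$, assume the proposition for $j-1$, and abbreviate
\[
    N=N_j,\quad M=M_j,\quad a=a_{j-1},\quad b=b_{j-1},\quad
    \eta=\eta_{j-1},\quad \bar b=b+\eta M.
\]
We call the first $N$ qubits of $V_{m_j}$ the \emph{tags}, and the other $M$ qubits the \emph{core}.

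Let $c_1,\ldots,c_N$ be independent random vectors on the core. Each is obtained from a fresh copy of $(w^{(j-1)},Z(z))$, with $z\sim\Ber(\eta)^{M-m_{j-1}}$, by a uniform permutation of the core qubits. With independent bits $\zeta_{il}\sim\Ber(\eta)$, set
\[
    w_i=c_i+\sum_{i<l\le N}\zeta_{il}Z_l.
\]
The vectors $w_1,\ldots,w_N$ are independent. Moreover, $w_i$ belongs to the space $W_i$ spanned by the core and the tags $i+1,\ldots,N$. Up to an independent permutation of qubits, $(w_i,0)\in W_i\oplus V_r$ is the vector \eqref{eq:padded} of level $j-1$. Thus
\begin{equation}
\label{eq:wi-hidden}
    (w_i,0)\in W_i\oplus V_r\text{ is hidden for every }i\in[N]\text{ and }0\le r\le g.
\end{equation}

To make these vectors orthogonal, define $\psi_i:W_{i-1}\to V_{m_j}$ and $u_i$ by
\begin{equation}
\label{eq:ui}
    \psi_i(v)=v+\sum_{l<i}\ip v{w_l}Z_l,
    \qquad
    u_i=\psi_i(X_i+w_i),
\end{equation}
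and let $\iota:\F_2^N\to V_{m_j}$ be the linear map $\iota(s)=\sum_is_iu_i$. Note that the $X$-part of $u_i$ on the tags is $X_i$, and that the component of $u_i$ in $W_i$ is $w_i$.

\begin{lemma}
\label{lem:frame}
The map $\psi_i$ preserves the symplectic form, and its image is orthogonal to $u_1,\ldots,u_{i-1}$. The map $\iota$ is injective and has isotropic image. Furthermore,
\[
    |u_i|_X\le a+1,
    \qquad
    \E|u_i|_Z\le4\bar b.
\]
\end{lemma}

\begin{proof}
The vectors $Z_l$ with $l<i$ are orthogonal to each other and to $W_{i-1}$, so $\psi_i$ preserves the form. Let $v\in W_{i-1}$ and $l<i$. Then $\ip v{u_l}=\ip v{w_l}$, and $\ip{Z_{l'}}{u_l}=\delta_{ll'}$ for every tag $l'$. Therefore
\[
    \ip{\psi_i(v)}{u_l}=\ip v{w_l}+\ip v{w_l}=0.
\]
In particular, the $u_i$ are pairwise orthogonal. Their $X$-parts on the tags show that they are linearly independent.

The bound on $|u_i|_X$ is immediate. The law of $c_l$ is invariant under permutations of the core, with $|c_l|_X\le a$ and $\E|c_l|_Z\le\bar b$. So, for each fixed vector $c$ on the core,
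\begin{equation}
\label{eq:collision}
    \Pr\bigl[\ip c{c_l}=1\bigr]\le\frac{|c|_X\,\bar b+|c|_Z\,a}{M}.
\end{equation}
The coefficient of the tag vector $Z_l$ in $u_i$ is $\zeta_{il}$ if $l>i$, and is $\zeta_{li}+\ip{c_i}{c_l}$ if $l<i$. Since $M=aN$, we get
\[
    \E|u_i|_Z\le\bar b+\eta N+N\,\frac{2a\bar b}{M}\le4\bar b.
    \qedhere
\]
\end{proof}

The next lemma is the heart of the proof. It says that the image of a code of small codimension can be placed inside a Lagrangian without being noticed, even if a few of the $u_l$ are disclosed.

\begin{lemma}
\label{lem:planting}
Let $K\subset\F_2^N$ be a subspace of codimension at most $g-1$, and let $J\subset[N]$ satisfy $K\cap\F_2^J=0$. Given $\iota$, let $L_K$ be uniform in $\Lambda(\iota(K))$. Let $L_0$ be an independent uniform Lagrangian of $V_{m_j}$. Then
\[
    \bigl((u_l)_{l\in J},\,L_K\bigr)\approx\bigl((u_l)_{l\in J},\,L_0\bigr).
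\]
\end{lemma}

\begin{proof}
The hypotheses imply $|J|<g$. For $0\le i\le N$, put
\[
    K_i=K\cap\F_2^{J\cup[i]},
    \qquad
    R_i=\iota(K_i),
\]
and let $\mathcal H_i$ be the law of $((u_l)_{l\in J},L)$ with $L$ uniform in $\Lambda(R_i)$. Since $K_0=0$ and $K_N=K$, it suffices to prove $\mathcal H_{i-1}\approx\mathcal H_i$ for every $i=i(n)$. We may assume that $K_i\ne K_{i-1}$. Then $i\notin J$, and $K_i=K_{i-1}+\F_2\xi$ for some $\xi$ with $\xi_i=1$. Put $v=\iota(\xi)$, so that
\[
    v\in R_{i-1}^\perp,
    \qquad
    R_i=R_{i-1}+\F_2v.
\]
Define the side information
\[
    h=\bigl((w_l)_{l\ne i},\,\beta\bigr),
    \qquad
    \beta=\bigl(\ip{X_l+w_l}{w_i}\bigr)_{l\in J,\ l>i}.
\]
By \eqref{eq:ui}, the vectors $u_l$ with $l\in J\cup[i-1]$ can be computed from $h$. Let $U$ be their span. Then $h$ also determines the subspace $R_{i-1}\subset U$ and the vector $v+u_i\in U$.

Identify $R_{i-1}^\perp/R_{i-1}$ with a standard symplectic space by means of a basis computed from $h$. We claim that the class of $v$ in this quotient is hidden given $h$. Once the claim is proved, \eqref{eq:pseudo-plant} gives $\mathcal H_i\approx\mathcal H_{i-1}$.

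Suppose that an efficient algorithm $\mathcal A$ recovers $v+R_{i-1}$ from $(h,L,v+L)$ with probability $\epsilon$, where $L$ is uniform in $\Lambda(R_{i-1})$. A correct answer reveals $w_i$. Indeed, $u_i$ is the only element of $v+U$ whose $X$-part on the tags is $X_i$, and $w_i$ is its component in $W_i$. We use $\mathcal A$ to attack \eqref{eq:wi-hidden}.

Put
\[
    K'=K\cap\F_2^{[i-1]},
    \qquad
    R'=\iota(K')\subset R_{i-1},
    \qquad
    r=i-\dim K'.
\]
Since $\dim K'\ge(i-1)-(g-1)$, we have $r\le g$. Both $R'$ and $\psi_i$ depend only on $w_1,\ldots,w_{i-1}$. By Lemma~\ref{lem:frame}, $\psi_i$ induces an isometric embedding of $W_i$ into $R'^\perp/R'$. These spaces have dimensions $2(m_j-i)$ and $2(m_j-\dim K')$. Choosing a symplectic basis of the orthogonal complement of the image, we extend the embedding to an isometry
\begin{equation}
\label{eq:quotient}
    W_i\oplus V_r\simeq R'^\perp/R'
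\end{equation}
which depends only on $w_1,\ldots,w_{i-1}$.

Now suppose that we are given a uniform Lagrangian of $W_i\oplus V_r$ and the coset of $(w_i,0)$. Draw the vectors $w_l$ with $l\ne i$. Through \eqref{eq:quotient}, the challenge becomes
\[
    \bigl(L',\ \psi_i(w_i)+L'\bigr),
\]
where, conditionally on $w_1,\ldots,w_N$, the Lagrangian $L'$ is uniform in $\Lambda(R')$. Guess $\beta$ uniformly from a set $\mathcal B$ to be specified. If the guess is correct, then we know $h$. Since
\[
    v=\psi_i(w_i)+\psi_i(X_i)+(v+u_i),
\]
we can then compute $v+L'$. Lemma~\ref{lem:witt}(i) converts $(L',v+L')$ into $(L,v+L)$, with $L$ conditionally uniform in $\Lambda(R_{i-1})$. Running $\mathcal A$, we recover $w_i$ with probability at least
\begin{equation}
\label{eq:guess}
    \frac{\epsilon-\Pr[\beta\notin\mathcal B]}{|\mathcal B|}.
\end{equation}

If $j=1$, let $\mathcal B$ consist of all strings of the length of $\beta$. Then $|\mathcal B|\le2^g$, and comparison of \eqref{eq:guess} with \eqref{eq:base} gives $\epsilon\le2^{-g}$. This is negligible.

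If $j\ge2$, we show that $\beta$ is very sparse. Its coordinates are
\[
    \beta_l=\zeta_{il}+\ip{c_l}{c_i},
\]
and they are independent conditionally on $c_i$. As $\eta M\ge n^{1/d}$, the Chernoff bound gives $|c_i|_Z\le2\bar b$ except with negligible probability. For such $c_i$, inequality \eqref{eq:collision} shows that $\beta_l=1$ with conditional probability at most
\[
    \pi:=\eta+\frac{3a\bar b}{M}
    =\eta+\frac{3b}{N}+3a\eta
    \ll g^{j+1}n^{-(j-1)/d},
\]
where we used \eqref{eq:rates} and \eqref{eq:sizes} at level $j-1$. For $d\ge5$ and $j\ge2$, we have $d(j-1)-(j+2)\ge4j-7\ge1$. Hence
\[
    g\pi\ll n^{\frac{j+2}{d^2}-\frac{j-1}{d}}\le n^{-\gamma}.
\]
So, for every fixed integer $C\ge1$, the probability that $\beta$ has at least $C$ nonzero coordinates is $O_C(n^{-\gamma C})$.

Suppose that $\epsilon\ge n^{-c}$ for some constant $c$ and infinitely many $n$. Choose $C>c/\gamma$, and let $\mathcal B$ consist of the strings with fewer than $C$ nonzero coordinates. Then $|\mathcal B|\le g^C$, and \eqref{eq:guess} is at least $n^{-c}g^{-C}/2$ for infinitely many $n$. This contradicts \eqref{eq:wi-hidden}, and the claim follows.
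\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:induction}]
We complete the induction step. Fix $\ell$ and $r$, and write $k=k_j$. Let $s\sim\Ber(\eta_j)^N$ and $z\sim\Ber(\eta_j)^\ell$ be independent of each other and of $\iota$, and put $f=(s,z,0)\in\F_2^{N+\ell+r}$. Set
\[
    V=V_{m_j}\oplus V_{\ell+r},
    \qquad
    T=\{(0,Z(y)):y\in\F_2^{\ell+r}\}.
\]
The map
\[
    \tilde\iota:\F_2^N\oplus\F_2^{\ell+r}\to V,
    \qquad
    \tilde\iota(y_1,y_2)=\bigl(\iota(y_1),Z(y_2)\bigr),
\]
is injective and has isotropic image. We first prove that $\tilde\iota(f)=(\iota(s),Z(z),0)$ is hidden.

Suppose that an efficient algorithm $\mathcal A$ recovers this vector with non-negligible probability. Let $(A,Ax+f)$ be an instance of the problem in Lemma~\ref{lem:clean}, with $N+\ell+r$ rows and $k+g$ columns. Draw $\iota$, and then draw $L$ uniformly from $\Lambda(\tilde R)$, where $\tilde R=\tilde\iota(\im A)$. We can compute the coset
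\begin{equation}
\label{eq:coset}
    \tilde\iota(Ax+f)+L=\tilde\iota(f)+L.
\end{equation}
We will show that
\begin{equation}
\label{eq:looks-uniform}
    \bigl(\tilde\iota(f),L\bigr)\approx\bigl(\tilde\iota(f),L^*\bigr),
\end{equation}
where $L^*$ is an independent uniform Lagrangian of $V$.

Let $A_1$ consist of the first $N$ rows of $A$. Put $K=\im A_1$, and let $J$ be the support of $s$. By \eqref{eq:rates}, $|J|\le g/2$ except with negligible probability. In that case, $A_1$ has at least $k+3g/2-1$ rows outside $J$, and these have rank $k+g$ except with probability at most $2^{1-g/2}$. Fix $A_1$ and $f$ with both properties. Then $A_1$ is injective, $K$ has codimension $g-1$, and $K\cap\F_2^J=0$. Put $R=\iota(K)$. The remaining rows of $A$ are uniform, so $\tilde R$ is the graph of a uniform linear map from $R$ to $T$.

We identify $T^\perp/T$ with $V_{m_j}$. Each Lagrangian $P$ of $V$ then gives a Lagrangian
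\[
    \rho(P)=\bigl((P\cap T^\perp)+T\bigr)/T
\]
of $V_{m_j}$. Consider the set of Lagrangians
\[
    \Omega=\{P:\ P\cap T=0,\ R\subset\rho(P)\}.
\]
A Lagrangian $P$ with $P\cap T=0$ contains exactly one graph of a linear map $R\to T$ if $P\in\Omega$, and contains none otherwise. All such graphs lie in the same number of Lagrangians. Hence, given $\iota$ and the event $L\cap T=0$, our $L$ is uniform in $\Omega$. Moreover, $T$ embeds in $\tilde R^\perp/\tilde R$. Applying Lemma~\ref{lem:witt}(ii) in this quotient gives
\[
    \Pr[L\cap T\ne0]\le2^{k+g-m_j}\le2^{-M}.
\]
Similarly, $\Pr[L^*\cap T\ne0]\le2^{-m_j}$.

For a Lagrangian $L_1$ of $V_{m_j}$, let $\operatorname{lift}(L_1)$ be a uniform element of the fibre
\[
    \{P:\ P\cap T=0,\ \rho(P)=L_1\}.
\]
The isometries of $V_{m_j}$ permute these fibres transitively, so the fibres have equal size. The lift can be sampled efficiently: draw a uniform $P$ with $P\cap T=0$, and apply an isometry of $V_{m_j}$, chosen as a function of $\rho(P)$ and $L_1$, which carries $\rho(P)$ to $L_1$.

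In the notation of Lemma~\ref{lem:planting}, $\operatorname{lift}(L_K)$ is uniform in $\Omega$, and $\operatorname{lift}(L_0)$ is uniform among all $P$ with $P\cap T=0$. Given $\iota$, these laws are within negligible statistical distance of the laws of $L$ and $L^*$, respectively. Since $\tilde\iota(f)$ is computed from $(u_l)_{l\in J}$ and the fixed vector $f$, Lemma~\ref{lem:planting} proves \eqref{eq:looks-uniform}.

Given a vector and a Lagrangian, one can form the coset, run $\mathcal A$, and check its answer. So \eqref{eq:looks-uniform} shows that $\mathcal A$ recovers $\tilde\iota(f)$ from $L$ and the coset \eqref{eq:coset} with non-negligible probability. This yields $f$, and then $x$, because $A$ is injective except with negligible probability. We have contradicted Lemma~\ref{lem:clean}, so $\tilde\iota(f)$ is hidden.

It remains to control the weights. By Lemma~\ref{lem:frame} and \eqref{eq:rates},
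\[
    \E|\iota(s)|_X\le\eta_jN(a+1)=o(a_j),
    \qquad
    \E|\iota(s)|_Z\le4\eta_jN\bar b=o(b_j).
\]
Let $w^{(j)}$ be $\iota(s)$ conditioned on $|\iota(s)|_X\le a_j$ and $|\iota(s)|_Z\le b_j$. By Markov's inequality, this event has probability $1-o(1)$. It is independent of $z$ and does not involve $\ell$ or $r$. Hence \eqref{eq:padded} is hidden.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{maintheorem}]
By \eqref{eq:sizes},
\[
    m_{d-1}\ll n^{\frac{d-1}{d^2}+\frac{d-1}{d}}=n^{1-\gamma},
\]
so $m_{d-1}\le n$. Apply Proposition~\ref{prop:induction} with $j=d-1$, $\ell=n-m_{d-1}$, and $r=0$. We obtain a hidden vector in $V_n$ whose expected weight is at most
\[
    a_{d-1}+b_{d-1}+\eta_{d-1}n
    \ll g^{d+1}n^{1/d}
    \ll n^{\frac2d+\frac1{d^2}}.
\]
If $C_d$ is large enough, its weight is at most $t=\frac12C_dn^{2/d+1/d^2}$ with probability at least $1/2$. Conditioned on this event, the vector is still hidden. Lemma~\ref{lem:depolarize} now shows that $\SLPN(p)$ is hard for $2t/n\le p\le3/4$, and Lemma~\ref{lem:lsn} gives the assertion about LSN.
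\end{proof}

\section{Proof of Theorem \ref{converse} and Corollaries \ref{cor:equivalence}, \ref{cor:pke}}

Let $p$ and $L$ be as in Theorem~\ref{converse}, and put $q=4p/3$. Let $l_1,\ldots,l_n$ be the echelon basis of $L$, and define
\[
    \sigma(v)=\bigl(\ip v{l_1},\ldots,\ip v{l_n}\bigr).
\]
This map identifies $V_n/L$ with $\F_2^n$. The hypothesis therefore reads
\begin{equation}
\label{eq:syndrome}
    (L,\sigma(r))\approx(L,\alpha),
\end{equation}
where $r\sim\mathcal D_p$ and the uniform vector $\alpha\in\F_2^n$ are independent of each other and of $L$. We need this to remain true when one sparse parity of $r$ is disclosed. For uniform matrices, statements of this type are known as extended LPN \cite{KMP,Dot}.

\begin{lemma}
\label{lem:leak}
For every fixed $e\in V_n$ with $|e|\le2pn$,
\[
    \bigl(L,\sigma(r),\ip re\bigr)\approx\bigl(L,\alpha,\ip re\bigr).
\]
\end{lemma}

\begin{proof}
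Write $r=r'+r''$, where $r''$ is the restriction of $r$ to the qubits on which $e$ is nonzero. Then $r'$ and $r''$ are independent, and $\ip re=\ip{r''}e$. It is therefore enough to prove $(L,\sigma(r'))\approx(L,\alpha)$.

On one qubit, let $\delta_0$ be the point mass at zero and let $\upsilon$ be the uniform measure. The depolarizing law is $\mu=(1-q)\delta_0+q\upsilon$. Since $\upsilon*\upsilon=\upsilon$, the signed measure
\[
    \nu=\frac{\delta_0-q\upsilon}{1-q}
\]
satisfies $\mu*\nu=\delta_0$. Let $\nu_e$ be the product of copies of $\nu$ over the support of $e$, viewed as a signed measure on $V_n$. Then $r'$ has law $\mathcal D_p*\nu_e$. Also, since $p^2n=O(1)$,
\[
    \|\nu_e\|_1\le\left(\frac{1+q}{1-q}\right)^{2pn}=O(1).
\]
For an efficient test $\mathcal A$, put $F(v)=\Pr[\mathcal A(L,\sigma(v))=1]-\Pr[\mathcal A(L,\alpha)=1]$. Then
\[
    |\E F(r')|
    =\Bigl|\sum_v\nu_e(v)\,\E F(r+v)\Bigr|
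    \le\|\nu_e\|_1\max_v|\E F(r+v)|.
\]
The quantity $|\E F(r+v)|$ is the advantage in \eqref{eq:syndrome} of the test $(L,y)\mapsto\mathcal A(L,y+\sigma(v))$. It is negligible, uniformly in $v$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{converse}]
Suppose that an efficient algorithm $\mathcal A$ solves $\LPN(\eta)$ in dimension $n$, from $m$ samples, with non-negligible probability $\epsilon$. We construct a test that violates \eqref{eq:symp}.

Put $\theta_\omega=\frac12(1-(1-q)^\omega)$. If $|e|=\omega$, then $\ip re\sim\Ber(\theta_\omega)$. For $\omega\le2pn$ we have $\theta_\omega\le\eta$, so there is $\theta'_\omega$ such that the sum modulo two of independent bits with laws $\Ber(\theta_\omega)$ and $\Ber(\theta'_\omega)$ has law $\Ber(\eta)$.

Given $L$ and a coset, the test chooses a uniform element $y$ of the coset and a uniform integer $\omega\in[0,2pn]$. It draws independent $r_i\sim\mathcal D_p$ and $f_i\sim\Ber(\theta'_\omega)$, and runs $\mathcal A$ on the samples
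\[
    \bigl(\sigma(r_i),\ \ip{r_i}y+f_i\bigr),
    \qquad 1\le i\le m.
\]
It accepts if the output $x'$ satisfies $|y+\sum_ix'_il_i|\le2pn$.

A uniform coset contains a vector of weight at most $2pn$ with probability at most $(3n+1)^{2pn}2^{-n}$. So the test accepts a uniform coset with negligible probability.

If the coset is $e+L$ with $e\sim\mathcal D_p$, then $y=e+\sum_ix_il_i$, where $x$ is uniform and independent of $(L,e)$. Hence
\[
    \ip{r_i}y=\sigma(r_i)\cdot x+\ip{r_i}e.
\]
Except with negligible probability, $|e|\le2pn$. Fix such an $e$, and condition on $\omega=|e|$, an event of probability at least $1/(n+1)$. Applying Lemma~\ref{lem:leak} to one sample at a time, we may replace all the vectors $\sigma(r_i)$ by independent uniform vectors, keeping the bits $\ip{r_i}e$. This changes the probability that $\mathcal A$ outputs $x$ by a negligible amount, and it produces an exact instance of $\LPN(\eta)$. The test accepts whenever $\mathcal A$ outputs $x$. It therefore accepts with probability at least $\epsilon/(n+1)$, up to negligible error, which contradicts \eqref{eq:symp}.

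Finally, $\frac12(1-(1-q)^{2pn})\le qpn=\frac43p^2n$, and $(1-q)^{2pn}$ is bounded away from zero because $p^2n=O(1)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:equivalence}]
Given $\varepsilon$, choose $d\ge5$ with $2/d+1/d^2<\varepsilon$. Theorem~\ref{maintheorem} then shows that (i) implies (iii). Statements (ii) and (iii) are equivalent by Lemma~\ref{lem:lsn}, and (iii) clearly implies (iv). To deduce (i) from (iv), apply Theorem~\ref{converse} with $p=n^{-1+\varepsilon/3}$, for which $\frac43p^2n\le n^{-1+\varepsilon}$ when $n$ is large.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:pke}]
The first implication is Theorem~\ref{maintheorem} with $d=5$, since $-1+\frac25+\frac1{25}=-\frac{14}{25}<-\frac12$. The second follows from Lemma~\ref{lem:lsn} and Theorem~\ref{converse}.
\end{proof}

\end{document}
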